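\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\nn}{\mathbf n}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\spt}{spt}

\title{Hypersurfaces of small entropy are quasiconformally trivial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension, a hypersurface with entropy close to one is the image of a hyperplane under an ambient quasiconformal homeomorphism with dilatation close to one. We also prove that nearly minimal entropy gives no bi-Lipschitz control. This answers both of Semmes's parametrization questions for chord-arc surfaces with small constant.
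\end{abstract}

\maketitle

\section{Introduction}
By a \emph{hypersurface} we mean a nonempty, smooth, properly embedded submanifold of codimension one. The Colding--Minicozzi \cite{CM} \emph{entropy} of a hypersurface $\Sigma\subset\R^{n+1}$ is
\[
\lambda[\Sigma]=\sup_{y\in\R^{n+1},\,t>0}(4\pi t)^{-\frac n2}\int_\Sigma e^{-\frac{|x-y|^2}{4t}}\,d\cH^n(x).
\]
It is at least one, and hyperplanes attain this value. We assume throughout that $n\geq2$ and identify $\R^n$ with $\R^n\times\{0\}$. Our two main results are as follows.

\begin{thm}\label{QCThm}
For every $K>1$ there is an $\epsilon=\epsilon(n,K)>0$ so that, if $\Sigma\subset\R^{n+1}$ is a hypersurface with $\lambda[\Sigma]\leq1+\epsilon$, then $\Sigma=F(\R^n)$ for a $K$-quasiconformal homeomorphism $F$ of $\R^{n+1}$.
\end{thm}

\begin{thm}\label{LipThm}
For every $\epsilon>0$ and $L>1$, there exist in $\R^{n+1}$:
\begin{enumerate}
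\item a hypersurface with entropy at most $1+\epsilon$, obtained from $\R^n$ by a compactly supported isotopy, that is not $L$-bi-Lipschitz to $\R^n$;
\item a hypersurface with entropy at most $\lambda[\Sph^n]+\epsilon$, isotopic to $\Sph^n$, that is not $L$-bi-Lipschitz to any round sphere;
\item a hypersurface with entropy at most $1+\epsilon$, diffeomorphic to $\R^n$, that is not bi-Lipschitz to $\R^n$ with any constant.
\end{enumerate}
\end{thm}

Bernstein and Wang \cite{BW} proved that a closed connected hypersurface in $\R^4$ whose entropy does not exceed that of $\Sph^2\times\R$ satisfies the conclusion of the smooth Schoenflies conjecture. Another proof is in \cite{CCMS}, and extensions to $\R^5$ and $\R^6$ are in \cite{CMS}. These theorems give no estimate for the map that straightens the hypersurface. Since entropy is scale invariant, the natural estimates to ask for are bi-Lipschitz and quasiconformal ones. Weaker forms of stability are known. Closed hypersurfaces with entropy near $\lambda[\Sph^n]$ are Hausdorff close to round spheres \cite{BWHaus,SWang}. Hypersurfaces with entropy near one are flat in the sense of Reifenberg \cite{Reif}, and so have bi-H\"older parametrizations \cite{Chen}.

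For entropy near one, the question is an old one from harmonic analysis. Let $\Sigma$ be a connected unbounded hypersurface so that $\Sigma\cup\{\infty\}$ is smooth in $\Sph^{n+1}$, and let $\|\nn_\Sigma\|_*$ be the BMO norm of its unit normal with respect to the sets $\Sigma\cap B_r(p)$, $p\in\Sigma$. When this norm is small, $\Sigma$ is a \emph{chord-arc surface with small constant} in the sense of Semmes \cite{SemI,SemII,SemBMO}. Semmes asked whether such surfaces have bi-Lipschitz, or at least quasisymmetric, parametrizations with uniform bounds; see also \cite{DT}. He constructed $W^{1,p}_{loc}$ parametrizations in all dimensions, and quasisymmetric ones for $n=2$ by uniformization. Bi-Lipschitz parametrizations exist under stronger hypotheses, by work of Toro \cite{Toro}, M\"uller--\v Sver\'ak \cite{MS} and David--Toro \cite{DT}. For Ahlfors regular, linearly locally contractible spaces with large constants there are counterexamples, due to Semmes \cite{SemGood} for quasisymmetric maps in dimension three, and to Laakso \cite{Laakso} and Bishop \cite{Bishop} for bi-Lipschitz maps in dimension two. To our knowledge, with small constant the bi-Lipschitz question was open for all $n\geq2$ and the quasisymmetric one for all $n\geq3$.

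\begin{cor}\label{SemmesCor}
Given $K>1$, every chord-arc surface in $\R^{n+1}$ with sufficiently small constant is the image of $\R^n$ under a $K$-quasiconformal homeomorphism of $\R^{n+1}$. In particular, it has a uniformly quasisymmetric parametrization. Given $L>1$, there are chord-arc surfaces with arbitrarily small constant that have no $L$-bi-Lipschitz parametrization.
\end{cor}

We also obtain a quantitative Schoenflies theorem for closed hypersurfaces whose conformal volume \cite{LY} is nearly minimal.

\begin{cor}\label{ClosedCor}
For every $K>1$ there is an $\epsilon=\epsilon(n,K)>0$ so that the following holds. If $\Sigma\subset\Sph^{n+1}$ is a closed connected hypersurface all of whose M\"obius images have area at most $(1+\epsilon)\cH^n(\Sph^n)$, then $\Sigma$ is the image of an equator under a $K$-quasiconformal homeomorphism of $\Sph^{n+1}$.
\end{cor}

\begin{rem}
Theorem \ref{LipThm}(2) shows that the isotopies of \cite{BW} cannot be given uniform bi-Lipschitz bounds. We do not determine whether they can be given quasiconformal bounds: the constant $\epsilon$ in Theorem \ref{QCThm} is small and not explicit. Nor do we obtain new cases of the smooth Schoenflies conjecture.
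\end{rem}

Our basic tool, as in \cite{BW}, is mean curvature flow. It flattens $\Sigma$, but the distortion it produces along a trajectory has no uniform bound. The trajectories on which the distortion increases for the $(k+1)$-st time form a sparse subset of those on which it increases for the $k$-th time. It is therefore enough to show that the distortion of a map can always be \emph{decreased} by a definite amount on a sparse set, at a bounded cost elsewhere. This is Proposition \ref{ResetProp}, which replaces uniformization.

Its proof rests on a measure of distortion that satisfies a dichotomy. Where its gradient is an invertible matrix, we use a Lipschitz vector field with positive divergence on the sparse set. Fields of this kind are known; compare \cite{ACP,DPR,DMG}. Where its gradient is singular, it is concave in a rank-one direction. This is the phenomenon Iwaniec \cite{Iwaniec} discovered for the linear dilatation, and it lets us use the corrugations of Nash and Kuiper \cite{Nash,Kuiper}.

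For Theorem \ref{LipThm} we wrinkle a hypersurface along Sierpi\'nski carpets of tiny area. The key idea, that very small holes can exhaust the area while costing almost no length to avoid, is due to Bishop \cite{Bishop}. We combine it with a stretching argument in the style of Burago--Kleiner \cite{BK} and McMullen \cite{McM}.

\section{Preliminaries}
This section sets up notation and collects the facts we need about the flow and about quasiconformal maps.

\subsection{Basic notions}
We write $B_r(x)$ and $B^n_r(x)$ for open balls in $\R^{n+1}$ and $\R^n$, and drop $x$ when it is the origin. The open $r$-neighborhood of a set $Y$ is $N_r(Y)$, and $|E|$ is the Lebesgue measure of $E\subset\R^n$. For $p\in\Sigma$ let $D(p,r)=\Sigma\cap B_r(p)$. Bi-Lipschitz maps between subsets of Euclidean spaces are taken with respect to Euclidean distance. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $n$, and $C_k$ depends also on $k$. Note that $\cH^n(\Sigma\cap B_r(x))\leq C\lambda[\Sigma]r^n$.

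For an inner product $\gamma$ and a linear map $M$, set $M^*\gamma=\gamma(M\cdot,M\cdot)$. Inner products $\gamma,\gamma'$ are \emph{$\omega$-close} if $e^{-\omega}\gamma\leq\gamma'\leq e^\omega\gamma$, and \emph{conformally $\omega$-close} if this holds after multiplying one of them by a positive number.

\subsection{Mean curvature flow}
Let $X\colon\Sigma\times[0,T)\to\R^{n+1}$ solve $\partial_tX=\mathbf H$ with $X(p,0)=p$, and set $\Sigma_t=X(\Sigma,t)$. We regard the metric $g_t$, its Levi-Civita connection $\Gamma(g_t)$, the area measure $\mu_t$, the unit normal $\nn$ and the second fundamental form $A$ as objects on $\Sigma$. They satisfy
\begin{equation}\label{EvolEqn}
\begin{gathered}
|\partial_tg_t|\leq C|A|^2,\qquad |\partial_t\Gamma(g_t)|\leq C|A||\nabla A|,\\
\partial_t\,d\mu_t=-|\mathbf H|^2d\mu_t,\qquad(\partial_t-\Delta)\nn=|A|^2\nn.
\end{gathered}
\end{equation}

\begin{prop}\label{FlowProp}
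For every $\delta\in(0,1)$ there is an $\epsilon>0$ so that the following holds. If $\Sigma$ has bounded curvature and $\lambda[\Sigma]\leq1+\epsilon$, then its flow exists for all $t\geq0$, has bounded curvature and consists of proper embeddings. Moreover, for all $p\in\Sigma$ and $r>0$:
\begin{enumerate}
\item $t^{(k+1)/2}|\nabla^kA|\leq C_k\delta$ for $k\geq0$, and $|X(p,t)-p|\leq C\delta\sqrt t$;
\item on the ball of radius $1000r$ about $X(p,r^2)$ in the tangent plane there is a function with gradient at most $\delta$, whose graph lies in $\Sigma_{r^2}$ and contains $\Sigma_{r^2}\cap B_{1000r}(X(p,r^2))$;
\item $\int_{D(p,10r)}|\nn(\cdot,t)-\nn(p,r^2)|^2\,d\mu_t\leq\delta r^n$ for $0\leq t\leq r^2$.
\end{enumerate}
\end{prop}

\begin{proof}
The flow exists for a short time with bounded curvature \cite{EH}. By the monotonicity formula \cite{Huisken} its entropy, counted with multiplicity, stays at most $1+\epsilon$. So it remains embedded, White's regularity theorem \cite{White} gives $t|A|^2\leq C$, and it exists for all time.

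Normalize so that $r=1$, $X(p,1)=0$ and $\nn(p,1)=e_{n+1}$, and consider any sequence of such flows with $\epsilon\to0$. A subsequence converges locally smoothly for $t>0$ to a flow of entropy one. By the equality case of the monotonicity formula, this is the static plane $\R^n$. This proves (2) and the bound $t|A|^2\leq\delta^2$. The rest of (1) follows from the interior estimates of \cite{EH} and integration in time.

For (3), fix a large $R$ and let $\pi$ be the projection to $\R^n$. Let $\Omega\subset\Sigma$ be the set that $X(\cdot,1)$ maps to the graph over $B^n_{R+1}$. Along the sequence, $X(\cdot,t)-X(\cdot,1)\to0$ uniformly for $t\in[0,1]$, so $\pi\circ X(\cdot,t)|_\Omega$ has degree one over $B^n_R$. Let $G(z)=(4\pi)^{-n/2}e^{-|z|^2/4}$ on $B^n_R$ and $G=0$ elsewhere. By the degree formula and the entropy bound,
\[
\int_\Omega G(\pi X)\,(1-\nn\cdot e_{n+1})\,d\mu_t\leq1+o(1)-\int_{\R^n}G .
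\]
The right side is as small as we like for large $R$, and (3) follows.
\end{proof}

In the rest of this subsection $\Sigma$ is as in Proposition \ref{FlowProp}, with $\delta$ small depending on $n$. Let $\pi$ be the projection to the tangent space in (2), identified with $\R^n$. The formula
\[
x_{p,r}(q)=r^{-1}\pi\big(X(q,r^2)-X(p,r^2)\big)
\]
defines a chart on $D(p,500r)$ in which $r^{-2}g_{r^2}$ is $C\delta$-close to the Euclidean metric. Let $V_{p,r}$ be the preimage of $B_3^n$. Then $D(p,2r)\subset V_{p,r}\subset D(p,4r)$ and
\begin{equation}\label{ChartEqn}
\big||x_{p,r}(q)-x_{p,r}(q')|-r^{-1}|q-q'|\big|\leq C\delta\qquad\text{for }q,q'\in V_{p,r}.
\end{equation}
By \eqref{EvolEqn} and (1), for $r/2\leq s\leq2r$ the metric $r^{-2}g_{s^2}$ is also $C\delta$-close to Euclidean in this chart, and its $k$-th derivatives are bounded by $C_k$. Letting $r\to\infty$ shows that $\Sigma$ is connected and unbounded. Finally,
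\begin{equation}\label{AreaEqn}
cr^n\leq\mu_{r^2}(D(p,r))\leq\mu_0(D(p,r))\leq Cr^n.
\end{equation}

\begin{lem}\label{CarlesonLem}
For all $p\in\Sigma$ and $r>0$,
$\int_0^{r^2}\int_{D(p,r)}|A|^2\,d\mu_t\,dt\leq C\delta r^n$.
\end{lem}

\begin{proof}
Fix $R$, and let $M$ be the supremum of $r^{-n}$ times the left side over all $p$ and $r\leq R$. It is finite since the curvature is bounded. Fix $p$ and $r\leq R$, and scale so that $r=1$. Put $e=\nn(p,1)$ and $v=1-\nn\cdot e=\frac12|\nn-e|^2$. Let $\zeta$ be a cutoff supported in $B_3(p)$, equal to one on $B_2(p)$, with $|D^2\zeta|+|D\zeta|^2/\zeta\leq C$. By \eqref{EvolEqn},
\[
\frac d{dt}\int\zeta v\,d\mu_t=-\int\zeta|A|^2\,\nn\cdot e\,d\mu_t+\int v\left(\tr_{\Sigma_t}D^2\zeta+2D\zeta\cdot\mathbf H-\zeta|\mathbf H|^2\right)d\mu_t.
\]
The bracket is at most $C$. So Proposition \ref{FlowProp}(3) gives $\int_0^1\int\zeta|A|^2\,\nn\cdot e\leq C\delta$, and hence
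\[
\int_0^1\!\!\int_{D(p,1)}|A|^2\leq C\delta+3\iint_{\mathcal B}|A|^2,\qquad\mathcal B=\{(q,t)\in D(p,4)\times(0,1]:\nn\cdot e<\tfrac12\}.
\]
If $(q,s^2)\in\mathcal B$, then $\int_{D(q,s)}v\,d\mu_0\geq cs^n$, by \eqref{AreaEqn} and Proposition \ref{FlowProp}(3) at $(q,s)$. The Vitali lemma gives points $(q_i,s_i^2)\in\mathcal B$ so that the $D(q_i,s_i)$ are disjoint and the sets $D(q_i,3s_i)\times(0,9s_i^2]$ cover $\mathcal B$. Then $\sum s_i^n\leq C\int_{D(p,5)}v\,d\mu_0\leq C\delta$. In particular $3s_i\leq1$, and so $\iint_{\mathcal B}|A|^2\leq C\delta M$. Thus $M\leq C\delta+C\delta M$, which proves the lemma.
\end{proof}

\subsection{Quasiconformal maps and related concepts}
We use \emph{$K$-quasiconformal} in the sense of \cite{Vais}. The $K$-quasiconformal embeddings $G$ of a domain in a Euclidean space into that space, normalized by $G(x_0)=0$ and $|G(x_1)|=1$, form a compact family under locally uniform convergence \cite[\S\S19--21, 37]{Vais}. When $K=1$ they are smooth and conformal. A locally bi-Lipschitz embedding has \emph{distortion at most $H$} if the ratio of the extreme singular values of its differential is at most $H$ almost everywhere. It is then $H^{n-1}$-quasiconformal.

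A map $f$ is \emph{$\sigma$-similar} on a set $Y\cap B_r(p)$ if there is a \emph{ratio} $\alpha>0$ so that
\[
\big||f(x)-f(y)|-\alpha|x-y|\big|\leq\sigma\alpha r\qquad\text{for }x,y\in Y\cap B_r(p).
\]

\begin{lem}\label{SimilarLem}
For every $\sigma>0$ there are $\theta\in(0,\frac14)$ and $H>1$ so that each locally bi-Lipschitz embedding $G\colon B^n_1\to\R^n$ with distortion at most $H$ is $\sigma$-similar on $B^n_{2\theta}$.
\end{lem}

\begin{proof}
Normalize by $G(0)=0$ and $|G(e_1/2)|=1$. The normalized conformal embeddings are compact in $C^\infty_{loc}$, so for small $\theta$ they are all $\frac\sigma2$-similar on $B^n_{2\theta}$. As $H\to1$, every limit of normalized maps is conformal.
\end{proof}

\begin{prop}[Tukia--V\"ais\"al\"a]\label{TVProp}
For every $K>1$ there is an $s\in(0,1)$ so that the following holds. Let $G\colon\R^n\to\R^{n+1}$ be an embedding so that, for $0\leq t\leq1/s$,
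\[
|x-z|=t|y-z|\quad\text{implies}\quad|G(x)-G(z)|\leq(t+s)|G(y)-G(z)|.
\]
Then $G$ extends to a $K$-quasiconformal homeomorphism of $\R^{n+1}$.
\end{prop}

This is the extension theorem of \cite[\S5]{TV84}. The map is assumed there to be quasisymmetric, which here is automatic by \cite{TV80}.

\section{Basic distortion analysis}
We now introduce our measure of distortion and the two devices that decrease it.

Fix $\kappa\in(0,\frac1{10})$. Let $\phi(s)=e^{-1/(s-\kappa)}$ for $s>\kappa$ and $\phi(s)=0$ otherwise. Given inner products $h$ and $\gamma$ on an $n$-dimensional space, let $a_1^2\geq\dots\geq a_n^2$, with $a_i>0$, be the eigenvalues of $\gamma$ relative to $h$. Define
\[
\cD_h(\gamma)=\sum_{i,j}\phi\left(\log\frac{a_i}{a_j}\right),\qquad m=\phi\left(\tfrac32\kappa\right).
\]
This depends only on the conformal classes of $h$ and $\gamma$. It is smooth in $(h,\gamma)$, since it equals $\tr\phi(\frac12\log(G\otimes G^{-1}))$ for $G=h^{-1/2}\gamma h^{-1/2}$. Also,
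\begin{equation}\label{SpreadEqn}
\cD_h(\gamma)\leq m\quad\text{implies}\quad a_1/a_n\leq e^{3\kappa/2}.
\end{equation}
Let $P=P_h(\gamma)$ be the endomorphism determined by
\[
\frac d{ds}\Big|_{s=0}\cD_h\big((\Id+sM)^*\gamma\big)=\tr(PM)\qquad\text{for all }M.
\]
In an $h$-orthonormal eigenbasis of $\gamma$, it is diagonal with entries
\begin{equation}\label{PEqn}
p_i=\sum_j\phi'\left(\log\frac{a_i}{a_j}\right)-\sum_j\phi'\left(\log\frac{a_j}{a_i}\right).
\end{equation}

\begin{lem}\label{ConcaveLem}
Suppose $\cD_h(\gamma)=m$ and $\det P_h(\gamma)=0$. Then there are a covector $\xi$ and a vector $v_0$ so that the function $\Phi(v)=\cD_h((\Id+v\otimes\xi)^*\gamma)$ satisfies
\[
D\Phi(0)\neq0,\qquad D\Phi(0)v_0=0,\qquad D^2\Phi(0)(v_0,v_0)<0.
\]
\end{lem}

\begin{proof}
Choose a basis in which $h=\Id$ and $\gamma=S^2$, where $S=\mathrm{diag}(a_1,\dots,a_n)$. Since $\cD_h(\gamma)>0$, we have $\log(a_1/a_n)>\kappa$ and $p_1>0>p_n$. Pick $i$ with $p_i=0$. As $\log(a_1/a_n)<2\kappa$, the two sums in \eqref{PEqn} cannot both be positive, so both vanish. That is,
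\begin{equation}\label{NeutralEqn}
|\log(a_i/a_j)|\leq\kappa\qquad\text{for all }j.
\end{equation}
In particular $a_1>a_i>a_n$.

Let $\mathcal F(M)=\cD_\Id(M^TM)$, and let $Q$ be the quadratic form $\frac12D^2\mathcal F(S)$. Conjugation by diagonal matrices with entries $\pm1$ preserves $\mathcal F$ and fixes $S$. Therefore the space of diagonal matrices and the planes spanned by $e_je_l^T$ and $e_le_j^T$, for $j<l$, are mutually $Q$-orthogonal. On diagonal matrices, every term of $\mathcal F$ that involves the $i$-th entry vanishes to infinite order at $S$, by \eqref{NeutralEqn}. So $e_ie_i^T$ lies in the kernel of $Q$.

For $l\in\{1,n\}$ let $W_l=e_le_i^T-e_ie_l^T$. The singular values of the nontrivial $2\times2$ block of $S+sW_l$ have difference $|a_l-a_i|$ and sum $\sqrt{(a_l+a_i)^2+4s^2}$. Each of them thus increases by $s^2/(a_l+a_i)+O(s^4)$. As $p_i=0$,
\[
Q(W_l)=\frac{p_l}{a_l(a_l+a_i)}.
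\]
Let $y=y_1e_1+y_ne_n$ with $y_l^2=a_l/|p_l|$. For small $\beta>0$ consider the rank-one matrix
\[
R=(e_i+\beta y)(e_i-\beta y)^T=e_ie_i^T+\beta(y_1W_1+y_nW_n)-\beta^2yy^T.
\]
Since $D\mathcal F(S)M=\sum_lp_lM_{ll}/a_l$, we have $D\mathcal F(S)R=0$. Moreover,
\[
Q(R)=\beta^2\left(\frac1{a_1+a_i}-\frac1{a_n+a_i}\right)+O(\beta^3)<0.
\]
Take $\xi=(e_i-\beta y)^T$ and $v_0=S^{-1}(e_i+\beta y)$, so that $\Phi(sv_0)=\mathcal F(S+sR)$. Finally, $D\Phi(0)e_1=-\beta y_1p_1\neq0$.
\end{proof}

\begin{cor}\label{LoopCor}
Let $z_0$ be a pair of inner products on $\R^n$ as in Lemma \ref{ConcaveLem}. There are a neighborhood $\mathcal O$ of $z_0$, a covector $\xi$, a constant $c'>0$ and a smooth map $\ell\colon\mathcal O\times\R\times(\R/2\pi\mathbb Z)\to\R^n$, with $\ell(z,0,\theta)=0$, so that
\[
\cD_h\big((\Id+\partial_\theta\ell(z,s,\theta)\otimes\xi)^*\gamma\big)\leq\cD_h(\gamma)-c's^2
\]
for all $z=(h,\gamma)\in\mathcal O$, $|s|\leq c'$ and $\theta$.
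\end{cor}

\begin{proof}
Keep $\xi$ and $v_0$ fixed, and define $\Phi_z$ as in the lemma for $z$ near $z_0$. Choose $w=w(z)$ smoothly with $D\Phi_z(0)w=1$. Put $v=v_0-(D\Phi_z(0)v_0)w$ and $q=\frac12D^2\Phi_z(0)(v,v)$. Then $D\Phi_z(0)v=0$, and $q<0$ near $z_0$. Let
\[
\ell=s\sin\theta\,v-\tfrac14s^2q\sin2\theta\,w.
\]
By Taylor's theorem,
\[
\Phi_z(\partial_\theta\ell)-\Phi_z(0)=s^2q\left(\cos^2\theta-\tfrac12\cos2\theta\right)+O(s^3)=\tfrac12s^2q+O(s^3).\qedhere
\]
\end{proof}

\begin{lem}\label{DivLem}
For every bounded open set $E\subset\R^n$ there is a $C$-Lipschitz vector field $u$ on $\R^n$, smooth on $E$, with $|u|\leq C|E|^{1/n}$ and
\[
\Div u\geq1,\qquad|D^2u|\leq C/\dist(\cdot,\R^n\setminus E)\qquad\text{on }E.
\]
\end{lem}

\begin{proof}
Assume $E\neq\emptyset$ and write $|E|=|B^n_R|$. By Brenier's theorem \cite{Brenier}, there is an $R$-Lipschitz convex function $v$ on $\R^n$ whose gradient pushes Lebesgue measure on $E$ to Lebesgue measure on $B^n_R$. Its Alexandrov Hessian has determinant one almost everywhere on $E$ \cite[Theorem 4.4]{McCann}, and so has trace at least $n$ there.

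Let $w=\frac12|x|^2-v$, let $\hat w$ be the convex envelope of $w$, and set $\hat v=\frac12|x|^2-\hat w\geq v$. As $w$ grows quadratically, each $x$ is a convex combination $\sum t_jx_j$ with $\hat w(x)=\sum t_jw(x_j)$. Since $\hat w(x+y)\leq\sum t_jw(x_j+y)$,
\[
\hat v(x+y)-\hat v(x)\geq\sum_jt_j\big(v(x_j+y)-v(x_j)\big)\qquad\text{for all }y.
\]
Hence $\hat v$ is convex and $R$-Lipschitz. As $\hat w$ is convex too, $\hat v$ is $C^{1,1}$ with $0\leq D^2\hat v\leq\Id$. Consider a point where $v$ and $\hat v$ are twice differentiable. If $\hat v=v$ there, then $D^2\hat v\geq D^2v$. If not, then $\hat w$ is affine on an open segment through the point, so $D^2\hat v$ has the eigenvalue one. Thus $\Delta\hat v\geq1$ almost everywhere on $E$.

Let $d$ be the regularized distance to $\R^n\setminus E$ \cite[Chapter VI]{Stein}, and let $\zeta$ be a standard mollifier. For a small $\beta=\beta(n)>0$, set
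\[
u(x)=2\int D\hat v\big(x-\beta d(x)y\big)\zeta(y)\,dy.
\]
Differentiating under the integral gives the Lipschitz bound and $\Div u\geq2-C\beta$ on $E$. The bound on $D^2u$ is the usual one for a Lipschitz function mollified at scale $\beta d$.
\end{proof}

\section{Decreasing distortion on sparse sets}
In this section the two devices are combined on a manifold of bounded geometry.

\begin{defn}
A Riemannian $n$-manifold $(U,h)$ with charts $x_i\colon V_i\to B_3^n$, each onto, is \emph{uniform} if:
\begin{enumerate}
\item the sets $x_i^{-1}(B_1^n)$ cover $U$, and each $V_i$ meets at most $C$ of the others;
\item in each chart, $\frac12\Id\leq h\leq2\Id$ and $|D^kh|\leq C_k$ for all $k$.
\end{enumerate}
The constants here are fixed once and for all by Lemma \ref{TreeLem}. A set $E\subset U$ is \emph{$\eta$-sparse} if $|x_i(E\cap V_i)|\leq\eta$ for all $i$.
\end{defn}

The transition maps are isometries between metrics satisfying (2), so their derivatives of each order are uniformly bounded. Hence there is a partition of unity $\{\chi_i\}$ with $\spt\chi_i\subset x_i^{-1}(B^n_2)$ and with uniformly bounded derivatives of each order.

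\begin{prop}\label{ResetProp}
Given $\kappa$ and $\Lambda>0$, there are $c_*>0$ and $\eta>0$ so that the following holds. Let $(U,h)$ be uniform, let $E\subset U$ be open and $\eta$-sparse, and set $d_E=\dist_h(\cdot,U\setminus E)$. Let $\gamma$ be a smooth metric on $U$ with
\[
\cD_h(\gamma)\leq m\qquad\text{and}\qquad|\nabla^h\gamma|_h\leq\Lambda|\gamma|_h.
\]
Then there is a homeomorphism $\psi$ of $U$, smooth on $E$, so that:
\begin{enumerate}
\item with respect to $h$, the map $\psi$ is locally $(1+\kappa)$-bi-Lipschitz and moves each point by at most $\kappa$;
\item $\cD_h(\psi^*\gamma)\leq m-c_*$ on $E$;
\item on $E$, $\psi^*\gamma$ is conformal to a metric $\gamma'$ with $|\nabla^h\gamma'|_h\leq|\gamma'|_h/d_E$.
\end{enumerate}
\end{prop}

\begin{proof}
We will choose small numbers $t_1,t_2,\omega,\eta$, in this order. In this proof $C$ and $c$ may depend on $n$, $\kappa$ and $\Lambda$, while $C_\omega$ may also depend on $t_1$, $t_2$ and $\omega$. We call a tensor or map \emph{controlled} if its derivatives of each order in the charts are bounded by constants of the latter kind.

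After a conformal change, $\gamma$ has the same volume form as $h$ and $|\nabla^h\gamma|_h\leq C$. Mollifying in charts gives a controlled metric $\gamma_0$ with $|\gamma_0-\gamma|\leq\omega$.

\emph{Step 1: Three alternatives.} In any chart, $(h,\gamma)$ takes values in the compact set $\mathcal P$ of pairs of positive definite matrices with $\frac12\Id\leq h\leq2\Id$, $\det\gamma=\det h$ and $\cD_h(\gamma)\leq m$. Let $\mathcal Z\subset\mathcal P$ be the compact subset where $\cD=m$ and $\det P=0$. Cover it by finitely many neighborhoods $\mathcal O_j$ from Corollary \ref{LoopCor}, with data $\xi_j$ and $\ell_j$. Choose $\beta_j\in C_c^\infty(\mathcal O_j;[0,1])$ so that the interiors of the sets $\{\beta_j=1\}$ cover $\mathcal Z$. By compactness there is a $c_0>0$ so that, for each $z\in\mathcal P$, one of the following holds on the whole $c_0$-ball about $z$:
\begin{equation}\label{AltEqn}
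\cD\leq m-c_0;\qquad\beta_j=1\text{ for one fixed }j;\qquad|\det P|\geq c_0.
\end{equation}

\emph{Step 2: Corrugation.} Split the charts into at most $C$ families of pairwise disjoint charts. List all pairs consisting of a family and an index $j$, and number them $l=1,\dots,N$, where $N\leq C$. We inductively define controlled diffeomorphisms $\varphi_l$ of $U$ and set $\gamma_l=\varphi_l^*\gamma_{l-1}$. Fix a cutoff $\chi\in C_c^\infty(B^n_2;[0,1])$ equal to one on $B^n_1$. In each chart of the $l$-th pair, let $z(x)=(h(x),\gamma_{l-1}(x))$ and $s(x)=t_1\chi(x)\beta_j(z(x))$, and put
\[
\varphi_l(x)=x+\nu^{-1}\ell_j\big(z(x),s(x),\nu\,\xi_j(x)\big).
\]
Outside these charts set $s=0$. Wherever $s=0$, the map $\varphi_l$ is the identity. As $\gamma_{l-1}$ is controlled,
\[
\varphi_l(x)=x+O(C_\omega/\nu),\qquad D\varphi_l=\Id+\partial_\theta\ell_j\otimes\xi_j+O(C_\omega/\nu),
\]
where $|\partial_\theta\ell_j|\leq Ct_1$. We fix the frequency $\nu$, the same in all charts, so large that both errors are at most $\omega$ and
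\[
\big|\gamma_l-(\Id+\partial_\theta\ell_j\otimes\xi_j)^*\gamma_{l-1}\big|\leq\omega.
\]
Then $\varphi_l$ is a controlled diffeomorphism. By Corollary \ref{LoopCor}, at every point,
\[
|\gamma_l-\gamma_{l-1}|\leq C(t_1+\omega),\qquad\cD_h(\gamma_l)\leq\cD_h(\gamma_{l-1})-cs^2+C\omega.
\]
For small $t_1$ and $\omega\leq t_1$, all the pairs $(h,\gamma_l)$ stay within $c_0$ of $(h,\gamma)$ in every chart. Given a point of $U$, pick a chart in which it lies in $B_1^n$ and apply \eqref{AltEqn}. In the second alternative, $s=t_1$ at this point during one of the steps. So, with $c_1=\min\{c_0,ct_1^2\}$, each point satisfies either
\begin{equation}\label{AfterEqn}
\cD_h(\gamma_N)\leq m-c_1+C\omega,\quad\text{or}\quad\cD_h(\gamma_N)\leq m+C\omega\ \text{ and }\ |\det P_h(\gamma_N)|\geq c_0.
\end{equation}

\emph{Step 3: Expansion on $E$.} Sparseness gives $d_E\leq C\eta^{1/n}$. Let $u_i$ be the field of Lemma \ref{DivLem} for $x_i(E\cap V_i)$, regarded as a vector field on $V_i$, and let $u=\sum\chi_iu_i$. In any chart, $u$ is $C$-Lipschitz and $|u|\leq C\eta^{1/n}$. Derivatives of the $\chi_i$ and changes of chart alter the divergence only by terms bounded by $C\sup|u_i|$. Thus, on $E$, the field $u$ is smooth and
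\[
\tr Du\geq1-C\eta^{1/n},\qquad|D^2u|\leq C/d_E.
\]
Let $P=P_h(\gamma_N)$ and $B=-(\det P)\operatorname{adj}P$. This is a controlled field of endomorphisms with $PB=-(\det P)^2\Id$ and $|B|\leq C|\det P|$. Define
\[
\varphi_*(q)=\exp^h_q\big(t_2B(q)u(q)\big).
\]
In charts, $\varphi_*(x)=x+O(C\eta^{1/n})$ and $D\varphi_*=\Id+t_2B\,Du+O(C_\omega\eta^{1/n})$ almost everywhere. So $\varphi_*$ differs from the identity in each $x_i^{-1}(B^n_2)$ by a small map with small Lipschitz constant. It is therefore a locally bi-Lipschitz homeomorphism of $U$. On $E$ it is smooth, and Taylor's theorem gives
\[
\cD_h(\varphi_*^*\gamma_N)\leq\cD_h(\gamma_N)-(t_2-Ct_2^2)(\det P)^2+C_\omega\eta^{1/n}.
\]

\emph{Step 4: Conclusion.} Let $\psi=\varphi_1\circ\dots\circ\varphi_N\circ\varphi_*$. Item (1) holds when the four parameters are small. We have $\psi^*\gamma_0=\varphi_*^*\gamma_N$ and $|\psi^*\gamma-\psi^*\gamma_0|\leq C\omega$. So for small $t_2$, \eqref{AfterEqn} gives
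\[
\cD_h(\psi^*\gamma)\leq m-\min\{c_1,\tfrac12t_2c_0^2\}+C\omega+C_\omega\eta^{1/n}\qquad\text{on }E.
\]
This proves (2), with $c_*$ half of the minimum. Lastly, the metric $(\varphi_1\circ\dots\circ\varphi_N)^*\gamma$ is bounded by $C$ and has first derivatives bounded by $C_\omega$, while $|D^2\varphi_*|\leq Ct_2/d_E+C_\omega$ on $E$. Hence
\[
d_E\,|\nabla^h\psi^*\gamma|_h\leq Ct_2+C_\omega\eta^{1/n}\qquad\text{on }E.
\]
As $|\psi^*\gamma|_h\geq c$, this proves (3).
\end{proof}

\section{Curvature quantization and a tree-like structure}
We next organize the flow into generations and apply Proposition \ref{ResetProp} once per generation. This is a parabolic version of the stopping-time constructions in \cite{SemII}.

Let $\Sigma$ be as in Proposition \ref{FlowProp} and let $\tau\in(0,1)$. For $0\leq s\leq1$, set
\[
\cA(p,s)=\int_{s^2}^1|A|^2(p,t)\,dt.
\]
Let $U_0=\Sigma$, and let $U_k=\{p:\cA(p,0)>k\tau\}$ for $k\geq1$. These sets are open and nested. As the curvature is bounded, $U_{k_0}=\emptyset$ for some $k_0$. Using Euclidean distance, define
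\[
\rho_k=\min\left\{1,\tfrac1{100}\dist(\cdot,\Sigma\setminus U_k)\right\}.
\]
This function is $\frac1{100}$-Lipschitz and vanishes off $U_k$, and $\rho_0\equiv1$.

\begin{lem}\label{TreeLem}
If $\delta/\tau$ is small depending on $n$, then each nonempty $U_k$ carries a uniform metric $h_k$, with $h_0=g_1$, so that:
\begin{enumerate}
\item $U_{k+1}$ is $(C\delta/\tau)$-sparse in $U_k$, and $\rho_{k+1}\leq\frac12\rho_k$;
\item at $p\in U_k$, the metrics $h_k$ and $g_{s^2}$ are conformally $C\tau$-close whenever $\frac12\rho_{k+1}(p)\leq s\leq2\rho_k(p)$;
\item on $U_{k+1}$, the metrics $h_k$ and $h_{k+1}$ are conformally $C\tau$-close and
\[
c\,h_{k+1}\leq\frac{\rho_k^2}{\rho_{k+1}^2}\,h_k\leq Ch_{k+1},\qquad|\Gamma(h_k)-\Gamma(h_{k+1})|_{h_{k+1}}\leq C;
\]
\item on $U_{k+1}$, $\dist_{h_k}(\cdot,U_k\setminus U_{k+1})\geq c\rho_{k+1}/\rho_k$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a maximal set of points $p_i\in U_k$ with $|p_i-p_j|\geq\frac14\max\{r_i,r_j\}$ for $i\neq j$, where $r_i=\rho_k(p_i)$. Use the charts $x_i=x_{p_i,r_i}$ on $V_i=V_{p_i,r_i}$. Each point of $U_k$ is within $r_i/3$ of some $p_i$, and $0.96r_i\leq\rho_k\leq1.04r_i$ on $V_i$. So $V_i\subset U_k$, overlapping charts have nearly equal radii, and the overlap is bounded by a packing argument in $\R^{n+1}$. The transition maps have bounded derivatives, because $g_{r_i^2}$ is controlled in both charts. With $\{\chi_i\}$ a partition of unity as before, the metric
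\[
h_k=\sum_i\chi_i\,r_i^{-2}g_{r_i^2}
\]
is uniform. At a point $p\in U_k$, with $\rho=\rho_k(p)$, it is conformally $C\delta$-close to $g_{\rho^2}$ and
\begin{equation}\label{hkEqn}
\tfrac12g_{\rho^2}\leq\rho^2h_k\leq2g_{\rho^2},\qquad|\Gamma(h_k)-\Gamma(g_{\rho^2})|_{h_k}\leq C.
\end{equation}

We need two estimates on $\cA$. Suppose $|p-q|\leq100s$. The $g_{s^2}$-distance from $p$ to $q$ is at most $Cs$. As $|\partial_tg_t|\leq C\delta/t$, their $g_t$-distance is at most $Cs(t/s^2)^{1/4}$ for $t\geq s^2$. Since $|\nabla|A|^2|\leq C\delta t^{-3/2}$, integration gives
\begin{equation}\label{OscEqn}
|\cA(p,s)-\cA(q,s)|\leq C\delta.
\end{equation}
Second, $\mu_t$ decreases in $t$, so Lemma \ref{CarlesonLem} gives
\begin{equation}\label{MeanEqn}
\int_{D(p,4s)}\big(\cA(\cdot,0)-\cA(\cdot,s)\big)\,d\mu_{s^2}\leq C\delta s^n.
\end{equation}
We claim that
\begin{equation}\label{QuantEqn}
|\cA(p,\rho_k(p))-k\tau|\leq C\delta\qquad\text{for }p\in U_k.
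\end{equation}
This is trivial for $k=0$. Let $k\geq1$ and $\rho=\rho_k(p)$. If $\rho=1$, then $\cA(p,\rho)=0$. Otherwise some $q\notin U_k$ has $|p-q|=100\rho$, and $\cA(q,\rho)\leq k\tau$. So \eqref{OscEqn} gives the upper bound. By \eqref{MeanEqn} and \eqref{AreaEqn}, some $q\in D(p,\rho)\subset U_k$ has $\cA(q,\rho)\geq\cA(q,0)-C\delta>k\tau-C\delta$. So \eqref{OscEqn} gives the lower bound as well.

By \eqref{OscEqn} and \eqref{QuantEqn}, $\cA(\cdot,0)-\cA(\cdot,r_i)\geq\tau/2$ on $U_{k+1}\cap V_i$. Sparseness now follows from \eqref{MeanEqn}. If $\rho_{k+1}(p)>\frac12\rho_k(p)$, then $U_{k+1}$ would contain every $V_i$ through $p$, which is impossible. This proves (1).

By \eqref{QuantEqn}, the integral of $|A|^2(p,t)$ over $\rho_{k+1}(p)^2\leq t\leq\rho_k(p)^2$ is at most $2\tau$. This holds also when $p\notin U_{k+1}$, as then $\cA(p,0)\leq(k+1)\tau$. By \eqref{EvolEqn} and Proposition \ref{FlowProp}(1), all the metrics $g_{s^2}$ in (2) are $C\tau$-close to one another at $p$. This proves (2) and, with \eqref{hkEqn}, the comparisons of metrics in (3). With $\rho=\rho_k(p)$ and $\rho'=\rho_{k+1}(p)>0$, it also gives
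\[
|\Gamma(g_{\rho^2})-\Gamma(g_{\rho'^2})|_{h_{k+1}}\leq C\rho'\int_{\rho'^2}^\infty t^{-3/2}dt\leq C
\]
at $p$. Together with \eqref{hkEqn}, this completes (3). Finally, the closed $h_{k+1}$-ball of radius one about $p$ is a compact subset of a chart of $U_{k+1}$, on which $\rho_k$ and $\rho_{k+1}$ vary by bounded factors. Any path from $p$ to $U_k\setminus U_{k+1}$ must leave this ball, so (4) follows from (3).
\end{proof}

\begin{thm}\label{LocalThm}
For every $\sigma>0$ there is an $\epsilon>0$ so that the following holds. Let $\Sigma$ have bounded curvature and $\lambda[\Sigma]\leq1+\epsilon$. For all $p_0\in\Sigma$ and $R>0$, there is a map $f\colon D(p_0,2R)\to\R^n$ that is $3\sigma$-similar on $D(p,r)$ for all $p\in D(p_0,R)$ and $r\leq R$.
\end{thm}

\begin{proof}
Take $\theta$ and $H$ from Lemma \ref{SimilarLem}, and scale so that $R=\theta$. Choose $\kappa$ small compared with $\sigma\theta$, $\theta$ and $H-1$. Let $c_*$ and $\eta$ be given by Proposition \ref{ResetProp} for this $\kappa$ and for a constant $\Lambda=\Lambda(n)$ specified below. Choose $\tau\leq\kappa$ so small that passing from $h_k$ to $h_{k+1}$ raises $\cD$ by at most $c_*$ on $\{\cD\leq m\}$. This is possible by Lemma \ref{TreeLem}(3). Then choose $\delta\leq\tau$ so that Lemma \ref{TreeLem} applies and each $U_{k+1}$ is $\eta$-sparse in $U_k$. Proposition \ref{FlowProp} now determines $\epsilon$.

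We construct bijections $\psi_k$ of $\Sigma$, each the identity off $U_k$, so that $\Psi_k=\psi_0\circ\dots\circ\psi_{k-1}$ has the following property:
\begin{itemize}
\item[$(*_k)$] On $U_k$, the map $\Psi_k$ is a smooth embedding, and $\Psi_k^*g_1$ is conformal to a metric $\gamma$ with $\cD_{h_k}(\gamma)\leq m$ and $|\nabla^{h_k}\gamma|_{h_k}\leq\Lambda|\gamma|_{h_k}$.
\end{itemize}
The identity map $\Psi_0$ satisfies $(*_0)$. Assuming $(*_k)$, let $\psi_k$ and $\gamma'$ be given by Proposition \ref{ResetProp} for $(U_k,h_k)$, $\gamma$ and $E=U_{k+1}$. On $U_{k+1}$, the metric $\Psi_{k+1}^*g_1$ is conformal to $\gamma'$, and $\cD_{h_{k+1}}(\gamma')\leq m$ by the choice of $\tau$. By Proposition \ref{ResetProp}(3) and Lemma \ref{TreeLem}(3), (4),
\[
|\nabla^{h_{k+1}}\gamma'|_{h_{k+1}}\leq|\nabla^{h_k}\gamma'|_{h_{k+1}}+C|\gamma'|_{h_{k+1}}\leq C|\gamma'|_{h_{k+1}}.
\]
The last constant depends only on $n$, and we take it as $\Lambda$. This proves $(*_{k+1})$. By Proposition \ref{ResetProp}(1) and \eqref{ChartEqn},
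\begin{equation}\label{MoveEqn}
|\psi_k(q)-q|\leq C\kappa\rho_k(q)\qquad\text{for all }q\in\Sigma.
\end{equation}
As $\rho_k\leq2^{-k}$, every $\Psi_k$ moves points by at most one. So we may define
\[
f=x_{p_0,1}\circ\Psi_{k_0}.
\]

Fix $p\in D(p_0,\theta)$ and $r=\theta s$ with $0<s\leq1$. Choose $k$ so that $\rho_{k+1}(p)<s\leq\rho_k(p)$. On $V_{p,s}$ we have $\frac12\rho_{k+1}\leq s\leq2\rho_k$, and in particular $V_{p,s}\subset U_k$. Consider the locally bi-Lipschitz embedding
\[
G=x_{p_0,1}\circ\Psi_k\circ\psi_k\circ x_{p,s}^{-1}\colon B_3^n\to\R^n.
\]
Measure the factors with the metric $h_k$ before $\Psi_k$ and with $g_1$ after it. By Lemma \ref{TreeLem}(2), Proposition \ref{ResetProp}(1), $(*_k)$ and \eqref{SpreadEqn}, the distortion of $G$ is at most $1+C\kappa\leq H$. So $G$ is $\sigma$-similar on $B^n_{2\theta}$, with some ratio $\alpha$.

Let $\Psi'=\psi_{k+1}\circ\dots\circ\psi_{k_0-1}$. For $j>k$ we have $\rho_j\leq2^{k+2-j}s$ on $V_{p,s}$. Summing \eqref{MoveEqn}, we see that $\Psi'$ moves each point of $D(p,r)$ by at most $C\kappa s$. Thus $x_{p,s}\circ\Psi'$ maps $D(p,r)$ into $B^n_{2\theta}$, and $f=G\circ x_{p,s}\circ\Psi'$ there. By \eqref{ChartEqn}, for $q,q'\in D(p,r)$,
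\[
\left||f(q)-f(q')|-\frac\alpha s|q-q'|\right|\leq\alpha(2\sigma\theta+C\kappa)\leq3\sigma\,\frac\alpha s\,r.\qedhere
\]
\end{proof}

\section{An obstruction to bi-Lipschitz maps}
This section is independent of the flow. We first check that wrinkles of small slope on a set of small area cost little entropy.

\begin{lem}\label{EntropyLem}
Let $S$ be a hypersurface of finite entropy. Let $f_j$ be smooth functions on $S$, supported in a fixed compact set, with $|\nabla f_j|\leq b$, $\sup|f_j|\to0$ and $\cH^n(\spt f_j)\to0$. Then their normal graphs $S_j$ satisfy
\[
\limsup_{j\to\infty}\lambda[S_j]\leq\max\{\lambda[S],\sqrt{1+b^2}\}.
\]
\end{lem}

\begin{proof}
Consider Gaussian integrals over $S_j$ with centers $y_j$ and scales $t_j$, and pass to a subsequence. If $t_j$ is bounded below, or if $y_j$ stays away from the compact set, they differ by $o(1)$ from the corresponding integrals over $S$. Otherwise $t_j\to0$ and $y_j\to p\in S$. Given $b'>b$, there is a ball about $p$ in which $S_j$, for large $j$, is a graph over part of $T_pS$ with slope at most $b'$. This ball contributes at most $\sqrt{1+b'^2}$, and its complement contributes $o(1)$.
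\end{proof}

Fix $L>1$ and $b>0$. In the rest of this section $C$ may also depend on $L$ and $b$. For a map $G$ and a segment $I=[x,y]$ of length $|I|$, the \emph{stretch} is $\st(I)=|G(x)-G(y)|/|I|$. When a segment is subdivided, some piece has at least the same stretch.

\begin{lem}\label{HoleLem}
The following holds for all sufficiently small $a>0$. Let $Z\subset\R^{n+1}$ be $r$-separated, let $I\subset\R^n$ be a segment with $|I|\geq a^{-n-1}r$, and let $G\colon N_{3r}(I)\to\R^{n+1}$ be $L$-bi-Lipschitz. Then there is a segment $I'\subset N_{2r}(I)$ with
\[
|I'|\geq ar,\qquad G(I')\cap N_{2ar}(Z)=\emptyset,\qquad\st(I')\geq\st(I)-Ca^{n+1}.
\]
\end{lem}

\begin{proof}
Let $d=4Lar$ and $R=r/(8L)$. From each nonempty set $G^{-1}(B_{2ar}(z))$, $z\in Z$, pick one point and call it a center. The set lies in the open $d$-ball about its center. The centers are $4R$-separated, so there are at most $C|I|/r$ of them. Translate $I$ by a vector $v\perp I$ with $|v|\leq r$. By averaging over $v$, we can arrange that the line through $I+v$ passes within $2d$ of at most $Ca^{n-1}|I|/r$ centers.

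For each such center, take the segment of length $2R$ on the line whose midpoint is nearest to it. Replace this segment by the two equal sides of an isosceles triangle of height $5d$. The replacements occur in disjoint balls of radius $2R$ about the centers, and each adds length at most $25d^2/R\leq Ca^2r$. The new curve stays at distance at least $2d$ from all centers, and it is a graph of small slope over the line.

The part of this curve over $I+v$ has length at most $(1+Ca^{n+1})|I|$. It lies in $N_{2r}(I)$, and its endpoints are within $2r$ of those of $I$. Divide it into arcs with lengths in $[d/2,d]$. Their chords have length at least $ar$ and stay at distance at least $d$ from all centers. By the triangle inequality, one chord has stretch at least
\[
\frac{\st(I)|I|-4Lr}{(1+Ca^{n+1})|I|}\geq\st(I)-Ca^{n+1}.\qedhere
\]
\end{proof}

Let $W(x)=b_0\sum_{i=1}^{n+1}2^i\sin x_i$, where $b_0>0$ is chosen so that $|DW|\leq b/2$. This function is not constant on any line in $\R^{n+1}$. Indeed, among the terms with a given nonzero frequency along the line, the one with the largest index has greater amplitude than the others combined.

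\begin{lem}\label{WrinkleLem}
There are $c_2>0$ and $N\in\mathbb N$, depending on $n$, $L$ and $b$, so that the following holds. Let $I$ be a segment with $1\leq|I|\leq2$. Let $G\colon I\to\R^{n+1}$ be $L$-bi-Lipschitz, with image within $c_2$ of the normal graph of $W$ over some affine hyperplane. Then one of the $N$ equal pieces of $I$ has stretch at least $\st(I)+2c_2$.
\end{lem}

\begin{proof}
If not, take counterexamples with $c_2\to0$ and $N\to\infty$. As $W$ is periodic, a subsequence converges after translations to a bi-Lipschitz curve on such a graph, whose Lipschitz constant equals its stretch. This curve is a straight segment, so $W$ is affine on a nondegenerate segment. Being analytic and bounded, $W$ is then constant on a line, a contradiction.
\end{proof}

\begin{prop}\label{StretchProp}
Let $S$ be a hypersurface and let $\ell,\omega>0$. There is an $f\in C_c^\infty(S\cap B_3)$ with
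\[
|f|\leq\omega,\qquad|\nabla f|\leq b,\qquad\cH^n(\spt f)\leq\omega,
\]
and there is an $\ell'\in(0,\ell/2)$, so that the normal graph $S'$ of $f$ has the following property. If $I\subset\R^n$ is a segment with $|I|\geq\ell$ and $G\colon N_\ell(I)\to N_{\ell'}(S')\cap B_1$ is $L$-bi-Lipschitz, then some segment $I'\subset N_\ell(I)$ has $|I'|\geq\ell'$ and $\st(I')\geq\st(I)+c_2$.
\end{prop}

\begin{proof}
Let $a$ be small and $J=\lceil a^{-n-1/2}\rceil$. Starting from $Y_0=S\cap\bar B_2$, we define radii with $r_1\leq a^{n+1}\ell$ and $r_{j+1}\leq a^{n+2}r_j$, and compact sets $Y_j$, for $1\leq j\leq J$. Let $Z_j$ be a maximal $r_j$-separated subset of $Y_{j-1}$ and put
\[
Y_j=Y_{j-1}\setminus N_{ar_j}(Z_j).
\]
For small $r_j$, the disjoint sets $S\cap B_{ar_j}(z)$, $z\in Z_j$, have total area at least $2ca^n\cH^n(Y_{j-1})$. The area of $S\cap N_{r_j}(Y_{j-1})\setminus Y_{j-1}$ tends to zero with $r_j$. So we can choose $r_j$ so that $\cH^n(Y_j)\leq(1-ca^n)\cH^n(Y_{j-1})$. As $a\to0$ we have $Ja^n\to\infty$ and $Ja^{n+1}\to0$. Fix $a$ so small that $\cH^n(Y_J)<\omega$ and $CJa^{n+1}\leq c_2$, with $C$ from Lemma \ref{HoleLem}.

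Choose $\chi\in C^\infty_c(S\cap B_3;[0,1])$ equal to one on $Y_J$, with support of area at most $\omega$. For large $\nu$, let
\[
f(x)=\nu^{-1}\chi(x)W(\nu x),\qquad\ell'=\nu^{-1}\min\{1/N,c_2/2\}.
\]
Then $f$ and $\ell'$ satisfy the stated bounds.

Given $I_0=I$ and $G$, apply Lemma \ref{HoleLem} successively with $Z_1,\dots,Z_J$ to obtain segments $I_1,\dots,I_J$. All the neighborhoods involved lie in $N_\ell(I)$, and $\st(I_J)\geq\st(I)-c_2$. For $j<J$ we have $I_J\subset N_{3r_{j+1}}(I_j)$. Hence $G(I_J)$ has distance at least $\frac32ar_j$ from $Z_j$ for every $j\leq J$.

Pass to a subsegment $I''$ of $I_J$ with length in $[1/\nu,2/\nu]$ and with at least the same stretch. Its image lies within $C/\nu$ of a point $p\in S$. If $\nu$ is large, independently of $I$ and $G$, then $S\cap B_{ar_J/4}(p)\subset Y_J$, so $\chi=1$ on this set. Consequently $\nu G(I'')$ lies within $c_2$ of the normal graph of $W$ over the affine tangent plane of $\nu S$ at $\nu p$. Lemma \ref{WrinkleLem} now gives $I'\subset I''$ with $|I'|\geq\ell'$ and $\st(I')\geq\st(I)+c_2$.
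\end{proof}

\begin{thm}\label{NoBallThm}
Let $S$ be a hypersurface of finite entropy, and let $\epsilon>0$, $L>1$ and $\varrho\in(0,1)$. There is a hypersurface $S^*$, obtained from $S$ by an isotopy supported in $B_4$ that moves points by less than $\varrho$, so that $\lambda[S^*]<\lambda[S]+\epsilon$ and there is no $L$-bi-Lipschitz embedding of $B^n_\varrho$ into $S^*\cap B_1$.
\end{thm}

\begin{proof}
Choose $b$ with $\sqrt{1+b^2}<1+\epsilon$. Let $S_0=S$ and $\ell_0=\varrho/4$. Obtain $(S_{k+1},\ell_{k+1})$ from $(S_k,\ell_k)$ by Proposition \ref{StretchProp}, with $\omega\leq\ell_k/4$. If $\omega$ is small enough at each step, the graphs are embedded and isotopic, and Lemma \ref{EntropyLem} keeps $\lambda[S_k]<\lambda[S]+\epsilon$. Let $S^*=S_{k_1}$, where $k_1>L/c_2$. Then $S^*\subset N_{\ell_k}(S_k)$ for all $k\leq k_1$.

Suppose $G\colon B_\varrho^n\to S^*\cap B_1$ is $L$-bi-Lipschitz. Begin with a segment of length $\ell_0$ centered at the origin and apply the proposition $k_1$ times. As $\sum\ell_k\leq\varrho/2$, we remain inside $B^n_\varrho$. The last segment has stretch greater than $L$, a contradiction.
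\end{proof}

\section{Concluding the proofs}

\begin{proof}[Proof of Theorem \ref{QCThm}]
Suppose first that $\Sigma$ has bounded curvature. Fix a small $\sigma$ and a point $p_0\in\Sigma$. Let $f_R$ be the map of Theorem \ref{LocalThm}, normalized so that $f_R(p_0)=0$ and its ratio on $D(p_0,1)$ is one. Since $\Sigma$ is connected and unbounded, each $D(p,r)$ contains a point at distance $r/2$ from $p$. Testing with this pair shows that the ratios on $D(p,r)\subset D(p',r')$ differ by a factor of at most $1+C\sigma$ when $r\leq r'\leq4r$.

Iterating this, on each bounded set we get upper and lower H\"older bounds for $f_R$ that are uniform for large $R$. We also get $|f_R(p)|\geq c|p-p_0|^{1/2}$ for $1\leq|p-p_0|\leq R/2$. So a subsequence converges to a proper, continuous injection $f\colon\Sigma\to\R^n$ that is $3\sigma$-similar on every $D(p,r)$. By invariance of domain, $f$ is a homeomorphism.

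Let $p,q,q'\in\Sigma$ be distinct, let $r=2\max\{|q-p|,|q'-p|\}$, and let $\alpha$ be the ratio on $D(p,r)$. The entries of the two pairs
\[
r^{-1}\big(|q-p|,|q'-p|\big)\qquad\text{and}\qquad(\alpha r)^{-1}\big(|f(q)-f(p)|,|f(q')-f(p)|\big)
\]
differ by at most $3\sigma$, and the larger entry of the first pair is $\frac12$. So for $\sigma$ small depending on $n$ and $K$, the map $f^{-1}$ satisfies the hypothesis of Proposition \ref{TVProp}. Its extension is the required $F$.

For general $\Sigma$, choose closed hypersurfaces that agree with $\Sigma$ in $B_j$ and have area at most $Cj^n$. Evolve them by the Brakke flows given by elliptic regularization \cite{Ilmanen}. For large $j$, monotonicity bounds all Gaussian density ratios centered in $B_{j/2}\times(0,j]$ by $1+2\epsilon$. White's theorem \cite{White} applies to these flows, so they are smooth on $B_{j/4}\times(0,j/2]$ with $t|A|^2\leq C$. A limit is a smooth flow $\{\Sigma_t\}_{t>0}$ whose slices have bounded curvature, entropy at most $1+2\epsilon$, and Hausdorff distance at most $C\sqrt t$ from $\Sigma$. After halving $\epsilon$, the first case gives $K$-quasiconformal maps $F_t$ with $F_t(\R^n)=\Sigma_t$. Precompose them with similarities preserving $\R^n$, so that $F_t(0)$ stays bounded and $|F_t(e_1)-F_t(0)|=1$. Any subsequential limit as $t\to0$ is the required $F$.
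\end{proof}

\begin{proof}[Proof of Theorem \ref{LipThm}]
Apply Theorem \ref{NoBallThm} with $2L$ in place of $L$ and with $\varrho=1/(100L)$. For (1), take $S=\R^n$. An $L$-bi-Lipschitz map of $\R^n$ onto $S^*$ would send a $\varrho$-ball into $B_1$, which is impossible. For (2), take $S=\partial B_{1/2}$, so that $S^*\subset B_1$. A round sphere that is $L$-bi-Lipschitz to $S^*$ has radius at least $1/(4L)$, and so contains a $2$-bi-Lipschitz copy of $B^n_\varrho$. This is again impossible. For (3), start from $\R^n$ and make the modification successively in the disjoint balls $B_4(10ke_1)$, $k\geq2$, with $L=k$ and with $2^{-k}\epsilon$ in place of $\epsilon$. The entropy bound passes to the limit by Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Corollary \ref{SemmesCor}]
By Proposition \ref{FlowProp}(3) with $t=0$ and by \eqref{AreaEqn}, the normals of the hypersurfaces in Theorem \ref{LipThm}(1) have arbitrarily small BMO norm. This proves the last assertion.

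For the first, we use the following result of Semmes \cite{SemI,SemBMO}. Given $\eta>0$, if $\|\nn_\Sigma\|_*$ is small enough, then every $D(p,r)$ lies within $\eta r$ of a hyperplane and has area at most $(1+\eta)|B_r^n|$. Take chord-arc surfaces $\Sigma_j$ with constants tending to zero, translated and dilated arbitrarily. Their area ratios are uniformly bounded. Any limit $\mu$ of their area measures is supported in a hyperplane, and $\mu(B_r(x))\leq|B_r^n|$ for $x\in\spt\mu$. So $\mu$ is at most the area measure of that hyperplane. Hence $\lambda[\Sigma_j]\to1$, and Theorem \ref{QCThm} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ClosedCor}]
Take hypersurfaces satisfying the hypothesis with $\epsilon_j\to0$. Stereographic projection from a point of each gives connected unbounded hypersurfaces $\Sigma_j=\partial\Omega_j\subset\R^{n+1}$ with uniformly bounded area ratios. By Theorem \ref{QCThm}, it suffices to show $\lambda[\Sigma_j]\to1$. Let $\mathfrak m$ be the spherical probability measure on $\R^{n+1}$.

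Suppose that translates and dilates of the $\Omega_j$ converge in $L^1(\mathfrak m)$ to a set $\Omega$ with $0<\mathfrak m(\Omega)<1$. After a further similarity, $\mathfrak m(\Omega)=\frac12$. The spherical perimeter of $\Omega$ is at most $\cH^n(\Sph^n)$, so equality holds in the isoperimetric inequality and no area is lost in the limit. Thus $\partial\Omega$ is a sphere or a hyperplane, and the area measures converge to its area measure.

For $p\in\Sigma_j$, let $e_j(p,r)$ be the $L^1(\mathfrak m)$-distance from $(\Omega_j-p)/r$ to the family of half-spaces through the origin. It is uniformly continuous in $\log r$ and, for fixed $j$, tends to zero uniformly as $r\to0$. Suppose $\sup e_j>\omega$ along a subsequence, for some small $\omega>0$. Let $r_j$ be the first radius with $\sup_pe_j(p,r_j)=\omega$, and choose $p_j$ with $e_j(p_j,r_j)\geq\omega/2$. Normalize so that $p_j=0$ and $r_j=1$, and pass to a limit $\Omega$ as above. The relative isoperimetric inequality gives $\cH^n(\Sigma_j\cap B_r(p))\geq cr^n$ for $p\in\Sigma_j$ and $r\leq1$. So $\Sigma_j\to\partial\Omega$ locally in the Hausdorff sense. As $\Sigma_j$ is connected and unbounded, $\partial\Omega$ is a hyperplane through the origin. This contradicts $e_j(0,1)\geq\omega/2$.

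Therefore $\sup e_j\to0$. It follows that every limit of area measures of translates and dilates of the $\Sigma_j$ is either zero or that of a hyperplane, and so $\lambda[\Sigma_j]\to1$.
\end{proof}

\end{document}
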